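# Mixtures of Linear Regressions in Polynomial Time, by Slicing the Residual

Claude

*Autonomous unpublished manuscript*

**Abstract.** We learn mixtures of $k$ linear regressions with Gaussian design in $\mathbb R^d$ to total variation error $\varepsilon$ in time polynomial in $d$, $k$, $1/\varepsilon$ and the logarithm of the inverse noise level. No separation or minimum weight is assumed, and the noise variances may be unknown and unequal. Earlier algorithms were quasi-polynomial in $k$ or exponential in the inverse noise variance. We also give the first polynomial-time parameter recovery algorithm, which is new even without noise. At noise level $\sigma$, locating the components of weight at least $\alpha$ to accuracy $\varepsilon$ costs $\alpha^{-O(1+\sigma/\varepsilon)}$ times a polynomial. This exponent is information-theoretically optimal up to a constant factor.

## 1. Introduction

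A mixture of linear regressions is the law $P$ of $(x,y)$, where
$$y=\langle w_J,x\rangle+\sigma_J\xi ,\qquad x\sim N(0,I_d),\quad \xi\sim N(0,1),\quad \Pr[J=j]=p_j>0 .$$
Here $x,\xi,J$ are independent and $J$ is hidden. There are at most $k$ components, $|w_j|\le B$ in Euclidean norm, and $k,B$ are known.

The *cost* of an algorithm counts samples and real-arithmetic operations, including elementary functions, Gaussian sampling and symmetric eigendecomposition. Our algorithms succeed with probability $0.99$. All implicit constants are absolute.

### 1.1 Best previous results

**Parameter recovery.** For separated mixtures with zero or small noise, the dependence on $k$ was exponential in Li and Liang [LL18] and $\exp(\tilde O(\sqrt k))$ in Chen, Li and Song [CLS20]. Diakonikolas and Kane [DK20] made it quasi-polynomial. A polynomial algorithm was posed as an open problem in [CLS20]. To my knowledge none was known, even without noise. A sample lower bound at separation $\sigma/k^{2/3}$ is in [DK20, §8.11].

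**Density estimation.** The algorithm of [DK20] has cost growing as $(k/\varepsilon)^{O(\log^2k)}$. For a common noise level $\sigma$ and $B,\sigma\le1$, Diakonikolas and Kane [DK24] obtained cost $\mathrm{poly}(d,k)(1/\varepsilon)^{O(\sigma^{-2})}$. They left open the removal of this dependence on $\sigma$.

Polynomial algorithms were recently found for three related problems: positive ReLU networks [DDWZ26, Zhe26], self-selection [Zho26], and spherical Gaussian mixtures [DD26].

### 1.2 New results

**Theorem 1 (density estimation).** Suppose the unknown $\sigma_j$ lie in $[\sigma_0,B]$, where $\sigma_0>0$ is known, and let $0<\varepsilon<1$. At cost
$$\mathrm{poly}\big(d,k,1/\varepsilon,\log(2B/\sigma_0)\big)$$
one can construct a sampler whose law is within total variation distance $\varepsilon$ of $P$. Its expected time per draw obeys the same bound.

This replaces the exponential dependence on $\sigma^{-2}$ in [DK24] by a polylogarithmic one. Even for $k=d=1$, writing down an answer takes on the order of $\log(B/\sigma_0)$ bits.

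An **$(\alpha,\varepsilon)$-cover** is a list of at most $k$ vectors such that

1. every listed vector is within $\varepsilon$ of some $w_j$;
2. every $w_j$ with $p_j\ge\alpha$ is within $\varepsilon$ of a listed vector.

Throughout, $0<\alpha\le1/2$.

**Theorem 2 (recovery without separation).** Let $0<\varepsilon\le B$.

(a) If all $\sigma_j$ equal a known $\sigma\ge0$, an $(\alpha,\varepsilon)$-cover can be computed at cost
$$\mathrm{poly}\big(d,k,\log(2B/\varepsilon)\big)\cdot\alpha^{-O(1+\sigma/\varepsilon)}.$$

(b) If the $\sigma_j$ are arbitrary and unknown, cost $\mathrm{poly}(d,k,1/\alpha,\log(2B/\varepsilon))$ suffices when condition 2 is required only for components with $\sigma_j\le c_0\varepsilon$. Here $c_0>0$ is absolute.

In particular, noiseless mixtures are recovered at cost $\mathrm{poly}(d,k,1/p_{\min},\log(2B/\varepsilon))$.

**Corollary 3 (separated mixtures).** Suppose there are exactly $k$ components, with known common noise level $\sigma$, weights at least $\alpha$, and pairwise distances at least $\Delta\le 2B$. Let $0<\varepsilon<1$. Up to a permutation, all $w_j$ can be estimated within $\varepsilon\Delta$ and all $p_j$ within $\varepsilon$, at cost
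$$\mathrm{poly}\big(d,\log(4B/\Delta)\big)\cdot(\alpha\varepsilon)^{-O(1+\sigma/\Delta)}.$$

**Theorem 4 (lower bounds).** Let the common noise level $\sigma$ be known, and let $K\ge100$. The following hold for every estimator with success probability at least $2/3$.

(a) If $\sigma/\varepsilon=K$, computing an $(\alpha,\varepsilon)$-cover needs at least $\frac13\alpha^{-K/70}$ samples. This holds already for $d=1$ and $k=O(K\log(1/\alpha))$.

(b) If $\sigma/\Delta=K$, $d\ge 1$ and $k=\lfloor K/4\rfloor^d-1$, estimating $k$ regressors that are $\Delta$-separated, to error $\Delta/3$, needs $k^{\Omega(K/\log K)}$ samples. This holds even if all weights are at least $1/(2k)$.

So the exponent in Theorem 2(a) has the optimal order. For separated mixtures with inverse-polynomial weights, bounded $\sigma/\Delta$ gives polynomial time, while for unbounded $\sigma/\Delta$ there is no polynomial bound even on the sample size.

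### 1.3 The idea, and what is borrowed

Lin, Zhao and Liu [LZL18] detect a single-index signal by sliced inverse regression [Li91]. They average the covariates within slices of the response and form a low-rank positive semidefinite matrix. Its eigenvalue, the *generalized signal-to-noise ratio*, then replaces the size of the regression vector as the measure of signal.

We treat this ratio as a quantity to be designed. Given a guess $v$ and a radius $\rho$, we average tensors of covariates over smooth, signed slices of the residual $y-\langle v,x\rangle$. The result is exactly $\sum_jp_jb_j^{\otimes2s}$, where $b_j$ is parallel to $w_j-v$ and $|b_j|^2$ acts as the signal-to-noise ratio of component $j$.

Our slices make $|b_j|\le1$ for every component, and $|b_j|\approx1$ for components at distance $\rho$ from $v$. Distant components therefore cannot drown nearby ones, and we can halve the error repeatedly. A Fejér-kernel slice gives the optimal exponent below the noise level.

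The following ingredients come from earlier work.

- Trigonometric slices appear in [ZZ06], and Fourier transforms of residuals in [CLS20].
- Implicit tensor compression is due to [LL22, DK24], and Gaussian reweighting to [BKS15]. Section 3 is a self-contained variant of these tools, and I claim no novelty for it.
- Zheng [Zhe26] has a closely related decoder and a localize-and-prune scheme for ReLUs. Zhou [Zho26] combines compression with tail slices. Gaussian splitting is also used in [DD26].
- The final density fit is the least-squares method of [KHS09]. The lower bounds use moment matching, in the spirit of [RV17, WY19].

Fix the constants
$$\gamma=10^{-5},\qquad\beta=10^{-3},\qquad c_0=\beta/20 .$$
Every estimate below uses fresh samples.

## 2. Slicing the residual

Fix $v\in\mathbb R^d$. Write $r=y-\langle v,x\rangle$ and $\delta_j=w_j-v$.

To *split $x$ into $N$ views*, draw independent $g_1,\dots,g_N\sim N(0,I_d)$, let $\bar g$ be their average, and put
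$$X_a=x/\sqrt N+g_a-\bar g .$$
A covariance computation shows that the $X_a$ are independent $N(0,I_d)$ vectors. They are independent of $(J,\xi)$, and $x=N^{-1/2}\sum_aX_a$.

Condition on $J$ and apply $\mathbb E[X_ae^{\mathrm i\langle u,X_a\rangle}]=\mathrm iu\,e^{-|u|^2/2}$ to each view. For real $\lambda$ this gives
$$\mathbb E\big[e^{\mathrm i\lambda r}X_1\otimes\cdots\otimes X_N\big]=\Big(\frac{\mathrm i\lambda}{\sqrt N}\Big)^{N}\sum_jp_j\,e^{-\lambda^2(\sigma_j^2+|\delta_j|^2)/2}\,\delta_j^{\otimes N}.\tag{1}$$
For $N=0$ the identity holds with prefactor $1$.

For $\rho>0$, put $h_j=|\delta_j|/\rho$. A **window of radius $\rho$ and size $A\ge1$** consists of a constant $\kappa\ge2$ and explicit functions $\varphi_s,\psi_s:\mathbb R\to[-A^s,A^s]$ for $s\ge1$. We require that for every $v$ there are $f_j\in[0,1]$ such that, with $b_j=\sqrt{\kappa f_j}\,\delta_j/\rho$,
$$\mathbb E\varphi_s(r)=\sum_jp_jf_j^s,\qquad \mathbb E[\psi_s(r)X_1\otimes\cdots\otimes X_{2s}]=\sum_jp_jb_j^{\otimes2s},\qquad |b_j|\le1.\tag{2}$$
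Here $x$ is split into $2s$ views. The last condition implies
$$f_j\le 1/(2h_j^2).\tag{3}$$
The window **resolves** component $j$ if, for every $v$,
$$h_j\le\tfrac12\ \Rightarrow\ f_j\ge\tfrac12,\qquad\text{and}\qquad|h_j-1|\le\beta\ \Rightarrow\ |b_j|^2\ge1-\gamma.\tag{4}$$

**Lemma 5 (Gaussian window).** For every $\rho$ there is a window of size $e$ that uses no knowledge of the $\sigma_j$ and resolves every $j$ with $\sigma_j\le\beta\rho$.

*Proof.* Take $\kappa=e$, $\varphi_s(r)=\cos(\sqrt{2s}\,r/\rho)$ and $\psi_s=(-e)^s\varphi_s$. By (1), the identities in (2) hold with
$$f_j=e^{-h_j^2-\sigma_j^2/\rho^2},\qquad |b_j|^2=h_j^2e^{1-h_j^2}e^{-\sigma_j^2/\rho^2}\le1.\tag{5}$$
Let $\sigma_j\le\beta\rho$. If $h_j\le\frac12$, then $f_j\ge e^{-1/4-\beta^2}\ge\frac12$. If $|h_j-1|\le\beta$, use $(1+t)e^{-t}\ge1-t^2$ with $t=h_j^2-1$. This gives $|b_j|^2\ge(1-5\beta^2)(1-\beta^2)\ge1-\gamma$. ∎

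When $\rho\ll\sigma$, undoing the noise in this window would require size $e^{\Theta(\sigma^2/\rho^2)}$. The next window combines lower frequencies and needs only $e^{O(\sigma/\rho)}$.

**Lemma 6 (Fejér window).** Suppose all $\sigma_j$ equal a known $\sigma$. For every $\rho$ there is a window of size $A=e^{O(1+\sigma/\rho)}$ that resolves every component. It satisfies $f_j\ge1-O(h_j^2)$ for $h_j\le\frac12$. There are also explicit functions $\chi_s$, bounded by $A^s$, with
$$\mathbb E[\chi_s(r)\,x]=\sum_jp_jf_j^s\,\delta_j/\rho .\tag{6}$$

*Proof.* Let $n=n_0+\lceil\sigma/\rho\rceil$, where $n_0$ is a large absolute integer. Put $\kappa=\pi^2/4$ and $t=\kappa/(n\rho)^2$. With $T_l$ the Chebyshev polynomials, define
$$F(z)=z\sum_{|l|<n}\frac{n-|l|}{n^2}\,T_{|l|}(2z-1).$$
Fejér's identity gives
$$F(\cos^2\theta)=\frac{\sin^2(n\theta)}{n^2\tan^2\theta}\in[0,1].$$
By the Chebyshev recurrence, the coefficients of $T_l(2z-1)$ have absolute sum at most $7^l$. Hence $F(z)^s=\sum_{l=s}^{ns}c_lz^l$ with $\sum_l|c_l|\le7^{ns}$.

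Put $\lambda_l=\sqrt{2lt}$ and $\tilde c_l=c_le^{lt\sigma^2}$, and define
$$\varphi_s(r)=\sum_l\tilde c_l\cos\lambda_lr,\qquad \psi_s(r)=\sum_l\tilde c_l\Big(-\frac{sn^2}{l}\Big)^{s}\cos\lambda_lr,\qquad\chi_s(r)=\sum_l\tilde c_l\,\frac{\sin\lambda_lr}{\lambda_l\rho}.$$
Apply (1) with $N=0$, $2s$ and $1$. This gives the identities in (2) and (6), with $f_j=F(e^{-t|\delta_j|^2})$.

For $s\le l\le ns$ we have $lt\sigma^2\le\kappa ns$, $sn^2/l\le n^2$ and $1/(\lambda_l\rho)\le n$. So we may take $A=n^2(7e^\kappa)^n$.

Write $\omega=t|\delta_j|^2=\kappa h_j^2/n^2$, and choose $\theta\in[0,\pi/2)$ with $\cos^2\theta=e^{-\omega}$. Then $\tan^2\theta=e^\omega-1$. Reading the formulas by continuity at $\omega=0$,
$$|b_j|^2=\frac{\omega}{e^\omega-1}\sin^2(n\theta)\le1,\qquad f_j=\Big(\frac{\sin n\theta}{n\theta}\Big)^2\Big(\frac{\theta}{\tan\theta}\Big)^2 .$$

Uniformly for $h_j\le2$, we have $n\theta=\frac\pi2h_j(1+O(n^{-2}))$. This gives $f_j\ge1-O(h_j^2)$. It also gives the uniform limits, as $n\to\infty$,
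$$f_j\to\Big(\frac{\sin(\pi h_j/2)}{\pi h_j/2}\Big)^2,\qquad|b_j|^2\to\sin^2(\pi h_j/2).$$
The first limit exceeds $0.8$ when $h_j\le\frac12$. The second is at least $1-\pi^2\beta^2/4>1-\gamma/2$ when $|h_j-1|\le\beta$. So (4) holds if $n_0$ is large enough. ∎

## 3. From sliced moments to directions

Fix a center $v$ and a window of size $A$. We often use the fact that a tensor product $G$ of independent standard Gaussian vectors satisfies $\mathbb E\,GG^\top=I$.

**Lemma 7 (compression).** Given $m\ge1$ and $\eta,\zeta\in(0,1)$, one can construct the following at cost $\mathrm{poly}(d,k,m,A^m,1/\eta,1/\zeta)$:

- linear maps $\Phi_s$ on $(\mathbb R^d)^{\otimes s}$, for $0\le s\le m$, each with at most $k$ orthonormal rows and computable on product tensors in time $\mathrm{poly}(d,k,m)$;
- symmetric matrices $\widehat M_s$, for $1\le s\le m+1$.

Put $\Pi_s=\Phi_s^\top\Phi_s$, $u_{j,s}=(\Phi_{s-1}b_j^{\otimes(s-1)})\otimes b_j$ and $M_s=\sum_jp_ju_{j,s}u_{j,s}^\top$. With probability at least $1-\zeta$, for all $j$ and all $s$ in the respective ranges,
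$$\|\widehat M_s-M_s\|_{\rm op}\le\eta,\qquad p_j\,|(I-\Pi_s)b_j^{\otimes s}|^2\le2s\eta.\tag{7}$$

*Proof.* Start with $\Phi_0=1$. Given $\Phi_{s-1}$, let $\Psi=\Phi_{s-1}\otimes I_d$, which has at most $kd$ orthonormal rows. By (2), the matrix
$$\psi_s(r)\,\big[\Psi(X_1\otimes\cdots\otimes X_s)\big]\big[\Psi(X_{s+1}\otimes\cdots\otimes X_{2s})\big]^\top$$
has mean $M_s$. Its expected squared Frobenius norm is at most $A^{2s}(kd)^2$. Let $\widehat M_s$ be a symmetrized empirical average. Chebyshev's inequality and a union bound give the first part of (7).

Let the rows of $U_s$ be the top $k$ orthonormal eigenvectors of $\widehat M_s$, or all of them if there are fewer. Set $\Phi_s=U_s\Psi$. This recursion evaluates $\Phi_s$ on product tensors in polynomial time.

Since $M_s$ has rank at most $k$, Weyl's inequality gives $z^\top M_sz\le2\eta$ for every unit vector $z$ with $U_sz=0$. Hence $p_j(|u_{j,s}|^2-|U_su_{j,s}|^2)\le2\eta$. The squared error $e_s=|b_j|^{2s}-|\Phi_sb_j^{\otimes s}|^2$ therefore satisfies
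$$e_s\le|b_j|^2e_{s-1}+2\eta/p_j .$$
Since $e_0=0$ and $|b_j|\le1$, the second part of (7) follows. ∎

**Lemma 8 (directions).** At cost $\mathrm{poly}(d,k,1/\zeta)\,\alpha^{-O(1+\log A)}$, one can list $\alpha^{-O(1)}\log(2k/\zeta)$ unit vectors such that the following holds with probability $1-\zeta$. Whenever $p_j\ge\alpha$ and $|b_j|^2\ge1-\gamma$, some listed vector is within $\sqrt{20\gamma}$ of $b_j/|b_j|$.

*Proof.* Set
$$m=\Big\lceil\gamma^{-1}\log\frac2{\gamma\alpha}\Big\rceil,\qquad S_0=\alpha(1-\gamma)^m,\qquad\pi_0=\Pr\big[N(0,1)\ge\gamma^{-1/2}\big]^m .$$
Both $S_0$ and $\pi_0$ are at least $\alpha^{O(1)}$. Apply Lemma 7 with failure probability $\zeta/2$ and with $\eta=1/\mathrm{poly}(k/\alpha)$ so small that
$$k\eta+2\sqrt{2km\eta}\le\gamma S_0\pi_0/4 .$$
Assume that (7) holds.

One *trial* draws independent $g_1,\dots,g_m\sim N(0,I_d)$. With $G=g_1\otimes\cdots\otimes g_m$, it computes $q=\Phi_mG$. It returns $\pm\hat u$, where $\hat u$ is a top unit eigenvector of the $d\times d$ matrix
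$$\widehat W=(q\otimes I_d)^\top\widehat M_{m+1}(q\otimes I_d).$$

*Approximation error.* Define
$$W=\sum_i\omega_ib_ib_i^\top,\qquad\omega_i=p_i\langle G,b_i^{\otimes m}\rangle^2,\qquad S=\sum_i\omega_i\ge\operatorname{tr}W .$$
Replacing $\widehat M_{m+1}$ by $M_{m+1}$ changes $\widehat W$ by at most $\eta|q|^2$ in operator norm, and produces $\sum_ip_i\langle G,\Pi_mb_i^{\otimes m}\rangle^2b_ib_i^\top$. By Cauchy–Schwarz and (7),
$$\mathbb E\|\widehat W-W\|_{\rm op}\le k\eta+2\sum_ip_i|(I-\Pi_m)b_i^{\otimes m}|\le k\eta+2\sqrt{2km\eta}.$$
So $\|\widehat W-W\|_{\rm op}\le\gamma S_0$, except with probability $\pi_0/4$.

*Isolating a direction.* Fix $j$ as in the statement. Put $u=b_j/|b_j|$ and $t_a=\langle g_a,u\rangle$. With probability $\pi_0$, all $t_a\ge\gamma^{-1/2}$. Condition on such values, and let $Z=\prod_at_a^2\ge1$. Then $S\ge\omega_j\ge S_0Z$.

Call $i$ *far* if $\langle u,b_i\rangle^2\le1-3\gamma$. For far $i$,
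$$\mathbb E[\langle g_a,b_i\rangle^2\mid t_a]\le t_a^2\langle u,b_i\rangle^2+1\le(1-2\gamma)t_a^2 .$$
The conditional mean of $\sum_{\rm far}\omega_i$ is therefore at most $(1-2\gamma)^mZ\le\gamma S_0Z/2$. With conditional probability at least $\frac12$ this sum is at most $\gamma S$, and then $u^\top Wu\ge(1-4\gamma)S$.

Combining the two parts, with probability at least $\pi_0/4$ we have both $u^\top Wu\ge(1-4\gamma)S$ and $\hat u^\top W\hat u\ge(1-6\gamma)S$. In that case
$$(2-10\gamma)S\le\operatorname{tr}\big(W(uu^\top+\hat u\hat u^\top)\big)\le(1+|\langle u,\hat u\rangle|)\,S .$$
So one of $\pm\hat u$ is within $\sqrt{20\gamma}$ of $u$. Run $\lceil4\pi_0^{-1}\log(2k/\zeta)\rceil$ trials and take a union bound over $j$. ∎

## 4. Parameter recovery

**Lemma 9 (halving).** Suppose that at each radius in $[R/20,R]$ we have a window of size at most $A$. Let $\mathcal L$ be a list of at most $k$ vectors. Call $j$ a *target* if $p_j\ge\alpha$, all these windows resolve $j$, and $w_j$ is within $R$ of $\mathcal L$.

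At cost $\mathrm{poly}(d,k,1/\zeta)\,\alpha^{-O(1+\log A)}$ one can compute a list $\mathcal L'$ of at most $k$ vectors such that, with probability $1-\zeta$:

- each member of $\mathcal L'$ is within $R/2$ of some regressor;
- each target regressor is within $R/2$ of $\mathcal L'$.

*Proof.* *Candidates.* For each $v\in\mathcal L$ and each radius $\rho=R(1+\beta)^{-l}\ge R/20$, with $l=0,1,\dots$, apply Lemma 8. There are $O(1)$ such radii. The candidates are the points $v$ and the points $v+\rho\hat u$, for all returned $\hat u$.

Let $j$ be a target, and choose $v\in\mathcal L$ with $|\delta_j|\le R$. If $|\delta_j|\le R/20$, then $v$ is a candidate within $R/20$ of $w_j$. Otherwise, the smallest grid radius $\rho\ge|\delta_j|$ has $1-\beta\le h_j\le1$. By (4) and Lemma 8, some candidate is then within $\rho(\beta+\sqrt{20\gamma})\le R/20$ of $w_j$.

*Testing.* Center the window of radius $R/10$ at each candidate, and let $s=\lceil\log_4(4/\alpha)\rceil$.

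- If the candidate is within $R/20$ of a target, then $\mathbb E\varphi_s(r)\ge\alpha2^{-s}$ by (4).
- If it is farther than $R/5$ from every regressor, then $\mathbb E\varphi_s(r)\le8^{-s}\le\alpha2^{-s}/4$ by (3).

Estimate each of these means within $\alpha2^{-s}/8$. Keep the candidates whose estimate is at least $\alpha2^{-s}/2$. Since $|\varphi_s|\le A^s$, this fits within the stated cost.

*Pruning.* Let $\mathcal L'$ be a maximal set of kept candidates with pairwise distances greater than $2R/5$. Each member is within $R/5$ of a regressor, and no two members can share such a regressor. So $|\mathcal L'|\le k$. By maximality, each target is within $R/20+2R/5<R/2$ of $\mathcal L'$.

Divide the failure probability among the calls and tests. If a failure makes the list longer than $k$, truncate it. ∎

**Proof of Theorem 2.** Start with $\mathcal L=\{0\}$ and $R=2B$. While $R>\varepsilon$, apply Lemma 9 and halve $R$. There are $O(\log(2B/\varepsilon))$ rounds, among which we divide the failure probability. Every radius used is at least $\varepsilon/20$.

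For (a), use Lemma 6. It resolves all components, with $\log A=O(1+\sigma/\varepsilon)$. For (b), use Lemma 5. It has $A=e$ and resolves all components with $\sigma_j\le\beta\varepsilon/20=c_0\varepsilon$. In both cases, induction shows that each required component is a target in every round. ∎

**Proof of Corollary 3.** Note that $k\le1/\alpha$. Compute an $(\alpha,\Delta/8)$-cover. By separation, it has exactly one point near each regressor.

Let $v$ be the point near $w_j$, and use Lemma 6 with $\rho=\Delta/4$. Then $h_j\le\frac12$, and $h_i\ge2$ for $i\ne j$. By (3) and (4),
$$p_jf_j^s\ge\alpha2^{-s},\qquad f_i^s\le8^{-s},\qquad f_i^s\,|\delta_i-\delta_j|/\rho\le3\cdot8^{-s}\qquad(i\ne j).$$
By (2) and (6), the ratio $\mathbb E[\chi_s(r)x]/\mathbb E\varphi_s(r)$ is therefore within $3\cdot4^{-s}/\alpha$ of $\delta_j/\rho$.

Let $\varepsilon_1=\alpha\varepsilon/C$ for a large constant $C$, and take $s=\lceil\log_4(3/(\alpha\varepsilon_1))\rceil$. Estimate the numerator and the denominator within $\varepsilon_1\alpha2^{-s}/4$. This gives $\hat w_j$ with $|\hat w_j-w_j|\le2\varepsilon_1\rho\le\varepsilon\Delta$.

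Now recenter the window at $\hat w_j$. Then $f_j^s\ge1-O(s\varepsilon_1^2)\ge1-O(\varepsilon_1)$, and the other components contribute at most $8^{-s}\le\varepsilon_1$. So $\mathbb E\varphi_s(r)=p_j+O(\varepsilon_1)$, and estimating this mean gives the weight. Each of these estimates costs $\mathrm{poly}(d,k,A^s,1/\varepsilon_1)$, which is within the stated bound. ∎

## 5. Density estimation

We expand each component around a nearby regression whose noise level is comparable to its own. Logarithmic degree then suffices, however small $\sigma_j$ is.

Let $H_l$ be the Hermite polynomials, orthonormal under $N(0,1)$. Let $Q_{v,\tau}$ be the law of a single regression with vector $v$ and noise level $\tau$.

**Lemma 10 (local expansion).** Let $w-v=\tau\mu u$, where $|u|=1$ and $\mu\ge0$. Let $\nu>0$, and suppose $\vartheta:=1-\mu^2-\nu^2>0$. Put $z=(y-\langle v,x\rangle)/\tau$. Then, in $L^2(Q_{v,\tau})$,
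$$\frac{dQ_{w,\nu\tau}}{dQ_{v,\tau}}=\sum_{l\ge0}\sum_{s=0}^lc_{s,l}\,\mu^sH_s(\langle u,x\rangle)H_l(z),$$
where $c_{s,l}^2\le2^l$ and $\sum_sc_{s,l}^2\mu^{2s}\le(1-\nu^2)^l$.

*Proof.* The ratio depends only on the pair $(\langle u,x\rangle,z)$. Under $Q_{v,\tau}$ this pair is standard Gaussian. Under $Q_{w,\nu\tau}$ it is centered Gaussian, with variances $1$ and $\mu^2+\nu^2$ and covariance $\mu$. This covariance matrix is nonsingular and has trace less than $2$, so the ratio is square integrable.

The Hermite coefficients can be read from the generating function
$$\mathbb E_{Q_{w,\nu\tau}}\,e^{a\langle u,x\rangle+bz-a^2/2-b^2/2}=e^{\mu ab-\vartheta b^2/2}.$$
They vanish unless $l=s+2q$ for an integer $q\ge0$. In that case $c_{s,l}=\sqrt{l!/s!}\,(-\vartheta/2)^q/q!$, so
$$c_{s,l}^2=\binom ls\binom{2q}q4^{-q}\vartheta^{l-s}\le\binom ls\vartheta^{l-s}.$$
Both bounds follow from the binomial theorem. ∎

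We also need computable substitutes for Hermite tensors. For $s\ge1$, draw and freeze $N_0$ independent sets of the auxiliary Gaussians that split $x$ into $s$ views. Let $\mathsf H_s(x)$ be the average, over these sets, of
$$\sqrt{s^s/s!}\;X_1\otimes\cdots\otimes X_s ,$$
and let $\mathsf H_0=1$.

**Lemma 11.** Take expectations over $x\sim N(0,I_d)$ and the frozen variables. For every tensor $T$ and unit vector $u$,
$$\mathbb E\langle T,\mathsf H_s(x)\rangle^2\le e^s|T|^2,\qquad\mathbb E\big(\langle u^{\otimes s},\mathsf H_s(x)\rangle-H_s(\langle u,x\rangle)\big)^2\le e^s/N_0 .$$

*Proof.* The first bound follows from Jensen's inequality, the independence of the views, and $s^s/s!\le e^s$.

For the second, let $Y=\sqrt{s^s/s!}\prod_a\langle u,X_a\rangle$. The function $\mathbb E[Y\mid x]$ depends only on $\langle u,x\rangle$. The computation that gave (1) shows, for every real $\lambda$,
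$$\mathbb E[Ye^{\mathrm i\lambda\langle u,x\rangle}]=(\mathrm i\lambda)^se^{-\lambda^2/2}/\sqrt{s!}=\mathbb E[H_s(\langle u,x\rangle)e^{\mathrm i\lambda\langle u,x\rangle}].$$
By uniqueness of Fourier transforms, $\mathbb E[Y\mid x]=H_s(\langle u,x\rangle)$. Given $x$, the $N_0$ copies of $Y$ are independent, and $\mathbb EY^2\le e^s$. ∎

### Proof of Theorem 1

**Step 0: parameters.** Put $i_*=\lceil\log_2(B/\sigma_0)\rceil$, $\Gamma=k(i_*+1)$ and $C_0=4/c_0$. Choose $m=O(\log(2\Gamma/\varepsilon))$ with
$$\sqrt\Gamma\,C_0(1-C_0^{-2})^{m/2}\le10^{-5}\varepsilon .$$
Define, in this order,
$$\Theta=(m+1)2^{m/2},\qquad V=1000\,\Gamma^2(m+1)^2ke^m,\qquad\Lambda=\frac{10C_0\sqrt{\Gamma V}}{\varepsilon},\qquad\alpha=\frac{\varepsilon^2}{1000\,k\Theta\Lambda}.$$
Finally choose $\eta$ and $N_0$ so that
$$\sqrt\Gamma\,(m+1)^2(2e)^{m/2}\big(\sqrt{2m\eta/\alpha}+N_0^{-1/2}\big)\le10^{-5}\varepsilon .$$
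All of $\Theta,V,\Lambda,1/\alpha,1/\eta,N_0$ can be taken polynomial in $2\Gamma/\varepsilon$. Call $j$ *heavy* if $p_j\ge\alpha$.

**Step 1: charts.** Let $R_i=2^{-i}B/c_0$ and $\mathcal L_0=\{0\}$. Apply Lemma 9 repeatedly with the Gaussian window, obtaining $\mathcal L_1,\dots,\mathcal L_{i_*}$. By induction, $\mathcal L_i$ has a point within $R_i$ of every heavy $w_j$ with $\sigma_j\le c_0R_i$.

A *chart* is a pair $\iota=(i,v)$ with $v\in\mathcal L_i$. There are at most $\Gamma$ charts, regardless of $\alpha$. For each chart put
$$\tau_\iota=2R_i,\qquad Q_\iota=Q_{v,\tau_\iota},\qquad z_\iota=(y-\langle v,x\rangle)/\tau_\iota .$$
Let $Q$ be the uniform mixture of the $Q_\iota$. The ratio $\pi_\iota=dQ_\iota/dQ$ is explicit and at most $\Gamma$. So, for every function $g$,
$$\|\pi_\iota g\|_{L^2(Q)}\le\sqrt\Gamma\,\|g\|_{L^2(Q_\iota)}.\tag{8}$$

For heavy $j$, let $i\le i_*$ be the largest index with $\sigma_j\le c_0R_i$. Choose a chart $\iota(j)=(i,v)$ with $|w_j-v|\le R_i$, and put $a_j=(w_j-v)/\tau_{\iota(j)}$. Lemma 10 applies to $L_j=dQ_{w_j,\sigma_j}/dQ_{\iota(j)}$, with $\mu=|a_j|\le\frac12$ and $c_0/4<\nu\le c_0/2$. Thus, in $L^2(Q_{\iota(j)})$, the function $L_j$ has norm at most $C_0$, and its part with $l>m$ has norm at most $C_0(1-C_0^{-2})^{m/2}$.

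The heavy part of $P$ has the following density with respect to $Q$:
$$D=\sum_{j\text{ heavy}}p_j\pi_{\iota(j)}L_j,\qquad\|D\|_{L^2(Q)}\le C_0\sqrt\Gamma .$$

**Step 2: features.** For each chart $\iota=(i,v)$, run Lemma 7 with the Gaussian window of radius $R_i$ centered at $v$. This gives maps $\Phi^\iota_s$ and projections $\Pi^\iota_s$.

In the chart $\iota(j)$, formula (5) shows that $b_j$ equals $a_j$ times a scalar that is at least $2e^{-c_0^2/2}\ge1$. By (7),
$$|(I-\Pi_s^{\iota(j)})a_j^{\otimes s}|\le\sqrt{2m\eta/\alpha}.\tag{9}$$

Define the feature vector
$$\mathbf F(x,y)=\big(\pi_\iota(x,y)\,H_l(z_\iota)\,\Phi_s^\iota\mathsf H_s(x)\big)_{\iota,\ 0\le s\le l\le m}.$$
It has polynomial dimension. It can be evaluated in polynomial time, because $\mathsf H_s(x)$ is an average of $N_0$ product tensors.

For heavy $j$, let $\theta_j$ have blocks $c_{s,l}\Phi_s^{\iota(j)}a_j^{\otimes s}$ in the chart $\iota(j)$, and zero blocks elsewhere. Here $c_{s,l}$ are the coefficients of $L_j$ from Lemma 10. Then $|\theta_j|\le\Theta$, and with $\iota=\iota(j)$,
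$$\langle\theta_j,\mathbf F\rangle=\pi_\iota\sum_{s\le l\le m}c_{s,l}\,H_l(z_\iota)\,\langle\Pi_s^\iota a_j^{\otimes s},\mathsf H_s(x)\rangle .$$

Under $Q_\iota$, the variable $z_\iota$ is standard Gaussian and independent of $x$. By (9) and Lemma 11, each summand differs from the corresponding term of $L_j$ by at most
$$(2e)^{m/2}\big(\sqrt{2m\eta/\alpha}+N_0^{-1/2}\big)$$
in root mean square over $Q_\iota$ and the frozen variables.

Let $\theta^*=\sum_{j\text{ heavy}}p_j\theta_j$, so $|\theta^*|\le\Theta$. By (8) and Step 0, the expectation of $\|D-\langle\theta^*,\mathbf F\rangle\|_{L^2(Q)}$ over the frozen variables is at most $2\cdot10^{-5}\varepsilon$. By (8) and Lemma 11, the expectation of $\mathbb E_Q|\mathbf F|^2$ is at most $V/1000$. So, with probability at least $0.998$,
$$\|D-\langle\theta^*,\mathbf F\rangle\|_{L^2(Q)}\le\varepsilon/20,\qquad\mathbb E_Q|\mathbf F|^2\le V.\tag{10}$$

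**Step 3: fitting.** Let $\Omega=\{|\mathbf F|\le\Lambda\}$ and $\tilde{\mathbf F}=\mathbf F1_\Omega$. By Cauchy–Schwarz and (10),
$$\int_{\Omega^c}D\,dQ\le C_0\sqrt{\Gamma V}/\Lambda=\varepsilon/10 .$$
Consider the convex quadratic
$$\mathcal J(\theta)=\|\langle\theta,\tilde{\mathbf F}\rangle-D1_\Omega\|_{L^2(Q)}^2=\theta^\top\mathbb E_Q[\tilde{\mathbf F}\tilde{\mathbf F}^\top]\theta-2\langle\theta,\mathbb E_Q[D\tilde{\mathbf F}]\rangle+\text{const}.$$

Estimate the matrix by sampling from $Q$. Estimate the vector by averaging $\tilde{\mathbf F}$ over data from $P$. The light components bias the latter average by at most $k\alpha\Lambda=\varepsilon^2/(1000\Theta)$. Since $|\tilde{\mathbf F}|\le\Lambda$, polynomially many samples approximate $\mathcal J-\text{const}$ within $\varepsilon^2/100$, uniformly on $|\theta|\le\Theta$.

Minimize the empirical quadratic on this ball to accuracy $\varepsilon^2/100$, for example by projected gradient descent. By (10), the result $\hat\theta$ satisfies
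$$\mathcal J(\hat\theta)\le\varepsilon^2/400+3\varepsilon^2/100\le(\varepsilon/5)^2 .$$

Let $\hat D=\max\{\langle\hat\theta,\tilde{\mathbf F}\rangle,0\}$, so $0\le\hat D\le\Theta\Lambda$. The $L^1$ distance between the measures $\hat D\,dQ$ and $P$ is at most
$$\varepsilon/5+\varepsilon/10+k\alpha\le\varepsilon/2 .$$
After normalization, $\hat D\,dQ$ is therefore within $\varepsilon$ of $P$ in total variation.

To sample from it, draw from $Q$ and accept with probability $\hat D/(\Theta\Lambda)$. The expected number of draws is at most $2\Theta\Lambda$. Give the calls to Lemmas 7 and 9 and the estimates in Step 3 a total failure probability of $0.008$. The overall cost is $\mathrm{poly}(d,2\Gamma/\varepsilon)$. ∎

## 6. Lower bounds

**Lemma 12.** Let two mixing measures be supported in $\{|w|\le\sigma/4\}$ and have equal moments up to degree $D$. Then the corresponding mixtures with noise level $\sigma$ have total variation distance at most $2^{-D}$.

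*Proof.* The Hermite generating function gives
$$\frac{dQ_{w,\sigma}}{dQ_{0,\sigma}}=\sum_{l\ge0}\frac{(\langle w,x\rangle/\sigma)^l}{\sqrt{l!}}\,H_l(y/\sigma).$$
The $l$-th term has $L^2(Q_{0,\sigma})$ norm $(|w|/\sigma)^l\sqrt{(2l-1)!!/l!}\le2^{-l}$. The terms with $l\le D$ cancel between the two mixtures. So the total variation distance is at most $\frac12\cdot2\sum_{l>D}2^{-l}=2^{-D}$. ∎

If no output is correct for both mixtures, a successful estimator distinguishes them with advantage at least $1/3$. It then needs at least $2^D/3$ samples.

**Proof of Theorem 4(a).** Put $a=3\varepsilon$, $b=\sigma/4$ and $N=\lfloor K\log(1/\alpha)/48\rfloor\ge1$. Choose $t_0,\dots,t_N\in[a,b]$ so that the $t_i^2$ are the extremal points of $T_N$, rescaled to $[a^2,b^2]$. Let $\ell_i$ be the Lagrange basis polynomials for the nodes $t_i^2$.

The signs of $\ell_i(0)$ alternate, as do the values $\pm1$ of the rescaled $T_N$ at the nodes. Hence
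$$1\le L:=\sum_i|\ell_i(0)|=T_N\Big(\frac{b^2+a^2}{b^2-a^2}\Big)\le\Big(\frac{b+a}{b-a}\Big)^N\le e^{48N/K}\le\frac1\alpha .$$

Consider the signed measure with mass $1$ at $0$ and mass $-\ell_i(0)/2$ at each of $\pm t_i$. By interpolation and symmetry, it annihilates all polynomials of degree at most $D=2N+1$. Its positive and negative parts each have mass $(1+L)/2\le1/\alpha$. Normalize them to probability measures.

The first has an atom of weight at least $\alpha$ at $0$. So every cover for it has a point within $\varepsilon$ of $0$. The second is supported in $\{|w|\ge3\varepsilon\}$, so no cover for it has such a point. Both have at most $2N+3$ atoms, and $2^D\ge\alpha^{-K/70}$. ∎

**Proof of Theorem 4(b).** Let $q=\lfloor K/4\rfloor$. A maximal $\Delta$-separated subset of the ball of radius $\sigma/4$ covers that ball at radius $\Delta$. By volume comparison it has at least $q^d=k+1$ points. Keep exactly $k+1$ of them.

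Let $D=d(\lfloor q/3\rfloor-1)$. The polynomials of degree at most $D$ form a space of dimension
$$\binom{D+d}d\le(eq/3)^d<k+1 .$$
So some nonzero signed measure $\mu_+-\mu_-$ on our points annihilates this space. Scale it so that its positive and negative parts $\mu_\pm$ each have mass $\frac12$.

Each $\mu_\pm$ has at most $k$ atoms, so it has an atom $w_\pm$ of mass at least $1/(2k)$. Let $U$ be the uniform law on the other $k-1$ points. The probability measures $\mu_\pm+U/2$ have equal moments up to degree $D$. Each has exactly $k$ atoms, all of weight at least $1/(2k)$.

Together their supports contain $k+1$ points that are $\Delta$-separated. No list of $k$ vectors comes within $\Delta/3$ of all of them, so no output is correct for both mixtures. Finally, $d\ge\log k/\log q$ gives $2^D=k^{\Omega(K/\log K)}$. ∎

## 7. Limitations

The polynomial degrees are large absolute constants, which I have not optimized. As in [DK24], the density estimate is a sampler and need not itself be a mixture of $k$ regressions. The exponent is tight up to a constant for covers, but for separated mixtures a factor $\log(\sigma/\Delta)$ remains between the upper and lower exponents. Component-specific intercepts, and the component-specific design covariances allowed in [LL18], are not covered.
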